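\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\vp}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\we}{\wedge}
\newcommand{\pd}{\partial}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Nil}{\mathit{Nil}}
\newcommand{\Sol}{\mathit{Sol}}
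\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\begin{document}
\parskip2pt

\title[The Calabi--Yau equation and torus symmetry]{The Calabi--Yau equation for torus-invariant almost-complex structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Calabi--Yau equation on a closed almost-K\"ahler 4-manifold whose almost-complex structure $J$ is preserved by a 2-torus action, or by the fibre translations of a torus bundle with unipotent monodromy. The structure may vary freely across the orbits, and the volume form need have no symmetry. We prove the a priori estimates conjectured by Donaldson in this setting, and deduce that every normalized volume form is attained in the given symplectic class if and only if $h_J^-=b^+-1$. In particular, the Calabi--Yau theorem holds for every toric almost-K\"ahler 4-manifold.
\end{abstract}

\maketitle

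\section{Introduction}

Yau's theorem \cite{Yau} identifies the K\"ahler forms in a fixed class with the volume forms of the correct total mass. The corresponding question makes sense on a closed connected almost-K\"ahler 4-manifold $(M,g,J,\Om)$, where $\Om=g(J\cdot,\cdot)$ is closed but $J$ need not be integrable. Given $F\in C^\infty(M)$ with
\begin{equation}\label{CY1}
\int_M e^F\Om^2=\int_M\Om^2,
\end{equation}
the \emph{Calabi--Yau problem} asks for a $J$-compatible symplectic form $\om$ such that
\begin{equation}\label{CY2}
\om^2=e^F\Om^2,\qquad [\om]=[\Om].
\end{equation}
Donaldson \cite{Don} showed that there is at most one solution, and conjectured that solutions obey a priori $C^\infty$ bounds. Weinkove \cite{W} and Tosatti--Weinkove--Yau \cite{TWY} reduced the conjecture to an estimate for a scalar potential, and obtained the bounds under a smallness condition on the Nijenhuis tensor and a curvature condition respectively. Further reductions appear in \cite{TW3,GP}; see \cite{Tos} for a recent account. A general existence statement for a scalar reformulation is announced in the preprint \cite{WZZZ}, on which nothing here relies.

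A second line of work uses symmetry to lower the dimension. Tosatti and Weinkove \cite{TW1} solved the problem on the Kodaira--Thurston manifold for $T^2$-invariant $F$. Fino, Li, Salamon and Vezzoni \cite[Theorem~1.1]{FLSV} solved it on quotients of $\Nil^3\times\R$ and $\Nil^4$ that fibre over a 2-torus, assuming that the structure is left-invariant, the fibres are Lagrangian, and $F$ comes from the base. Non-Lagrangian fibrations were treated in \cite{BFV1}. On the Kodaira--Thurston manifold, circle-invariant $F$ were treated in \cite{BFV2,TW3}, and some further structures $J$ in \cite{V}.

We have three aims:

\noindent(i) To allow every volume form.

\noindent(ii) To replace left-invariance of the structure by invariance of $J$ along tori, which need not be Lagrangian and are allowed to collapse.

\noindent(iii) To decide exactly when the problem is then always solvable.

Let $h_J^-$ be the dimension of the space of closed 2-forms $\xi$ with $\xi(J\cdot,J\cdot)=-\xi$, as in \cite{DLZ}. Such forms are self-dual and orthogonal to $\Om$, so $h_J^-\le b^+-1$.

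\begin{theorem}\label{main}
Let $(M,g,J,\Om)$ be a closed connected almost-K\"ahler $4$-manifold. Suppose that, on $M$ or on a finite cover, $J$ is invariant under either
\begin{itemize}
\item[(a)] an effective action of $T^2$, or
\item[(b)] the fibre translations of a $T^2$-bundle with unipotent monodromy over a closed surface.
\end{itemize}
Then the solutions of \eqref{CY2} are bounded in $C^\infty$ as long as $F$ stays in a bounded subset of $C^\infty(M)$. The problem has a solution, necessarily unique, for every $F\in C^\infty(M)$ satisfying \eqref{CY1} if and only if $h_J^-=b^+(M)-1$.
\end{theorem}

\begin{cor}\label{cor}
The Calabi--Yau problem has a unique solution for every smooth normalized volume form in each of the following cases:
\begin{itemize}
\item[(1)] $(M,\Om)$ is toric and $J$ is any torus-invariant compatible structure;
\item[(2)] $M$ is a nilmanifold modelled on $\Nil^4$, with any almost-K\"ahler structure for which $J$ is invariant under the fibre translations;
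\item[(3)] $M$ is a compact quotient of $\Nil^3\times\R$ or $\Nil^4$, with an almost-K\"ahler structure induced from a left-invariant one.
\end{itemize}
\end{cor}

The homogeneous case (3) already contains \cite[Theorem~1.1]{FLSV}. The main content of Theorem~\ref{main} is that homogeneity is unnecessary: in (1) and (2), $J$ depends on arbitrary functions of two variables and its Nijenhuis tensor may be as large as one likes. Bundles with hyperbolic monodromy are not covered; see Subsection~\ref{concl}.

Since $\om$ has no symmetry, there is no reduced equation, and we work with the trace $u$ of $\om$ on $M$ itself. Section~\ref{sym} puts (a) and (b) in a common form. Sections~\ref{AK} and~\ref{pot} use no symmetry: they reduce everything to an $L^2$ bound for $u$, and bound a potential for $\om$. In Section~\ref{est} we show that, where $u$ is large, $\om/u$ nearly vanishes on the tori in an integral sense. Its approximate kernel is then tangent to a family of holomorphic curves parametrized by $\C$. In Section~\ref{liou}, Liouville's theorem on these curves yields a correction to the potential, and Section~\ref{sol} uses it to obtain the $L^2$ bound.

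\section{Torus actions and torus bundles}\label{sym}

The proof uses the symmetry only through the following data.

\begin{defn}\label{def}
An \emph{admissible triple} on $(M,J)$ consists of commuting vector fields $X,Y$ and a closed 1-form $\tau$ with $\tau(X)=\tau(Y)=0$, such that
\begin{itemize}
\item $X$ preserves $J$, and so does $Y+tX$ for each local function $t$ with $dt=\tau$;
\item the set $Z$ where $X,Y$ are linearly dependent over $\R$ lies in a finite union of closed embedded $J$-holomorphic curves, any two of which meet in a finite set.
\end{itemize}
\end{defn}

Observe that $X$ commutes with $Y+tX$. Also, if $V$ preserves $J$ and commutes with $V'$, then it commutes with $JV'$.

\begin{ex}
In case (a), let $X,Y$ generate the action and put $\tau=0$. Then $Z$ consists of the points with infinite stabilizer. The fixed set of a circle subgroup is an almost-complex submanifold of real dimension at most 2. If the stabilizer of $x$ is 1-dimensional, the fixed set of its identity component contains the orbit of $x$, and so contains a curve through $x$. If $x$ is a fixed point, the kernel of either isotropy weight fixes a curve through $x$. Only finitely many stabilizers occur, so the triple is admissible.
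\end{ex}

\begin{ex}
In case (b), the transition maps are affine on the fibres, with linear parts $\left(\begin{smallmatrix}1&n\\0&1\end{smallmatrix}\right)$. The translations in the local trivializations are thus generated by fields $X,Y_\alpha$, where $X$ is global and $Y_\alpha-Y_\beta$ is a constant multiple of $X$. The hypothesis is that these fields preserve $J$. Patch the $Y_\alpha$ into a field $Y$ by a partition of unity on the base. Then $Y_\alpha=Y+t_\alpha X$ for local functions $t_\alpha$ on the base, and $\tau=dt_\alpha$ is globally defined. The triple is admissible, with $Z$ empty.
\end{ex}

\begin{ex}\label{nil}
For a left-invariant $J$ on $\Nil^3\times\R$, let $X,Y$ span the centre and put $\tau=0$. On $\Nil^4$ use the left-invariant coframe
\[ -dt,\qquad dy-t\,dz,\qquad dz,\qquad dx-t\,dy+\tfrac12t^2dz\]
of \cite{FLSV}, which is preserved by the fibre translations $\pd_x,\pd_y$. Take $X=\pd_x$, $Y=\pd_y+t\pd_x$ and $\tau=-dt$. Both triples are left-invariant, so they descend to the quotient by any lattice.
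\end{ex}

\section{Almost-K\"ahler structures with assigned volume}\label{AK}

From now on $\om$ solves \eqref{CY2}, with $F$ in a fixed bounded subset of $C^\infty(M)$. Positive constants $c,C$ depend on this subset and on the background data, but not on $\om$.

Norms and inner products of tensors refer to $\tilde g=\om(\cdot,J\cdot)$ unless they carry a subscript. Balls $B(x,t)$, the distance $r_x$ from $x$, and function spaces refer to $g$. Put
\[ dV=\tfrac12\om^2=e^FdV_g,\qquad \mu=\Om\we\om=u\,dV_g,\qquad \La=\int_Mu^2\,dV_g.\]
The two eigenvalues of $\tilde g$ relative to $g$ have sum $u$ and product $e^F$. Hence $u\ge2e^{F/2}$ and $\tilde g\le ug$, while $\int\mu=\int\Om^2$. For a 1-form $\alpha$, write $J\alpha=-\alpha\circ J$, and let $d^c=Jd$ on functions. We shall constantly use
\begin{equation}\label{basic}
|\alpha|^2dV\le|\alpha|_g^2\,\mu,\qquad
\int_M f\,dJ\alpha\we\om=-\int_M\langle df,\alpha\rangle\,dV.
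\end{equation}
Moreover, if a 2-form satisfies $\Theta(v,Jv)\ge k|v|_g^2$ for all $v$, then $\Theta\we\om\ge k\mu$.

We quote two results of Tosatti, Weinkove and Yau. The first is the differential inequality behind their second-order estimate \cite[Section~3]{TWY}, which in dimension four reads
\begin{equation}\label{TWY}
dd^c\log u\we\om\ge-C_0\,\mu.
\end{equation}
The second is that an upper bound for $u$ implies $C^\infty$ bounds for $\om$; see \cite[Sections~4--5]{TWY} and \cite[Theorem~3.3]{TW2}. Multiplying \eqref{TWY} by $u$ and integrating gives
\begin{equation}\label{du}
\int_M\frac{|du|^2}u\,dV\le C_0\La.
\end{equation}

\begin{lemma}\label{Lie}
For a fixed vector field $V$ on $M$, the form $\gamma_V=\mathcal L_V\om$ satisfies $\int|\gamma_V|^2dV\le C\La$. If $V$ preserves $J$, then $\int|\gamma_V|^2dV\le C$. Furthermore, $\|\log u\|^2_{H^1}\le C\La$.
\end{lemma}

\begin{proof}
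Since $\gamma_V$ is exact, its self-dual and anti-self-dual parts relative to $\tilde g$ have equal $L^2$ norms. The self-dual part consists of a multiple of $\om$ and the $J$-anti-invariant part. The former is bounded, because $2\gamma_V\we\om=\mathcal L_V(e^F\Om^2)$. Differentiating $\om(J\cdot,J\cdot)=\om$ shows that the latter has $g$-norm at most $Cu|\mathcal L_VJ|_g$. On anti-invariant forms the norms of $g$ and $\tilde g$ differ only by the factor $e^{F/2}$, and the first two claims follow.

Differentiating $u\,dV_g=\Om\we\om$ and using $|\Om|\le Cu$ gives $|V\log u|\le C(1+|\gamma_V|)$. Apply this to finitely many fields that span each tangent space, and note that $(\log u)^2\le Cu$.
\end{proof}

Fix a small $r_0\le1$. On $B(x,r_0)$ we use normal coordinates $z\in(T_xM,J_x)\cong\C^2$, with Euclidean norm $|z|=r_x$. The next function is a smoothing of Chirka's plurisubharmonic function $\log|z|+A|z|$, for which see \cite{IR}.

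\begin{lemma}\label{barrier}
Let $0<s\le t\le r_0$ and $\rho=(r_x^2+s^2)^{1/2}$. There is a smooth function $\ell$ supported in $B(x,t)$ with $|\ell|\le C(1+|\log s|)$, $|d\ell|_g\le C/\rho$ and
\[ dd^c\ell\we\om\ge\big(cs^{-2}1_{B(x,s)}-Ct^{-2}1_{B(x,t)}\big)\mu.\]
\end{lemma}

\begin{proof}
For a Euclidean unit vector $v$ and any function $f$,
\[dd^cf(v,Jv)=D^2f(v,v)+D^2f(Jv,Jv)+O(|df|_g).\]
As $Jv=iv+O(|z|)$, we have $(z\cdot v)^2+(z\cdot Jv)^2\le|z|^2+C|z|^3$, and therefore
\[ dd^c\log\rho\,(v,Jv)\ge\frac{2s^2}{\rho^4}-\frac C\rho,\qquad dd^c\rho\,(v,Jv)\ge\frac1\rho-C.\]
Take $\ell=\chi(|z|/t)\big(\log(\rho/t)+A\rho\big)$, where $A$ is a large constant and $\chi$ is a cutoff equal to 1 on $[0,\frac12]$ and supported in $[0,1)$. On the annulus $t/2\le|z|\le t$ one has $|dd^c\ell|_g\le Ct^{-2}$.
\end{proof}

Since $\int dd^c\ell\we\om=0$, there is a constant $C_1$ for which the ratios $\nu(x,t)=\mu(B(x,t))/(C_1t^2)$ satisfy
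\begin{equation}\label{mono}
\nu(x,t)\le1\quad(t>0),\qquad \nu(x,s)\le C\nu(x,t)\quad(s\le t\le r_0).
\end{equation}

\begin{prop}\label{L2}
We have $\max\log u\le C\La$.
\end{prop}

\begin{proof}
Let $w=\log u$ attain its maximum $L$ at $x_0$, and put $E=\|w\|_{H^1}$. We may assume $L$ large. Choose a regular value $l\in[L/3,L/2]$ of $w$, and let $U$ be the component of $\{w>l\}$ containing $x_0$. As $\int\mu\le C$, it has less than half the volume of $M$. Let $G\ge0$ be the Dirichlet Green function of $(U,\tilde g)$ with pole $x_0$, extended by zero. Let $m$ be the total mass of the measure $\fm=G\mu$.

For smooth $f$, the integral $-\int G\,dd^cf\we\om$ is $f(x_0)$ minus an average of $f$ over $\pd U$. Taking $f=w$ and using \eqref{TWY} gives $m\ge cL$. Taking $f=\ell$ with $t=r_0$ then gives
\[ \fm(B(x,s))\le Cms^2\qquad\text{for all $x$ and all } s\ge s_0:=e^{-5L}.\]
By the Gaussian upper bound, the heat kernel $p_t$ of $g$ satisfies $\int p_t(x,\cdot)\,\fm\le Cm(1+1/t)$ for $t\ge s_0^2$. So if $T$ is the heat operator at time $s_0^2$,
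\[ \|T\fm\|^2_{H^{-1}}=\int_0^\infty e^{-t}\iint p_{t+2s_0^2}\;\fm\otimes\fm\;dt\le Cm^2L.\]
Consequently $\int Tw\,\fm\le Cm\sqrt L\,E$.

To compare $w$ with $Tw$, recall that $\int|d\min(G,t)|^2dV=t$. Since $|\cdot|_g^2\le e^L|\cdot|^2$ on 1-forms, the Sobolev inequality of $g$ bounds the volume of $\{G\ge t\}$ by $Ce^{2L}t^{-2}$. Thus $\|G\|_{L^{4/3}}\le Ce^L$. Also $\|w-Tw\|_{L^2}\le s_0E$ and $|w-Tw|\le2L$, so that
\[ \int|w-Tw|\,\fm\le e^L\|G\|_{L^{4/3}}\|w-Tw\|_{L^4}\le Ce^{2L}(Ls_0E)^{1/2}\le C\sqrt E.\]
Altogether $Lm/3\le\int w\,\fm\le Cm\sqrt L\,E+C\sqrt E$. Hence $L\le C(1+E^2)$, and Lemma~\ref{Lie} applies.
\end{proof}

\section{The potential}\label{pot}

Let $\cG$ be the Green function of $g$, with a constant added so that
\[cr_x^{-2}\le\cG(x,\cdot)\le Cr_x^{-2},\qquad |d_x\cG(x,\cdot)|_g\le Cr_x^{-3},\]
and set $\vp(x)=-\int\cG(x,\cdot)\,\mu$. Then $\Delta_g\vp=u-2$. Up to normalization, this is the potential $\vp_0$ of \cite{W}, rather than the one that controls $u$ in \cite{W,TWY}. It accounts for $\om-\Om$ only up to an exact form, which we estimate first.

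\begin{lemma}\label{a}
There is a smooth $1$-form $a$ with $|a|_g\le C$ and
\begin{equation}\label{dec}
\om=\Om+dd^c\vp+da.
\end{equation}
For each $r\le r_0$ it splits as $a=a_1+a_2$ where, at each point $x$,
\[ |a_1|_g\le C(\nu(x,r)+r),\qquad |\nabla^ga_2|_g\le C\int_M(r_x+r)^{-3}\mu.\]
\end{lemma}

\begin{proof}
The form $\xi=\om-\Om-dd^c\vp$ is exact and $\xi\we\Om=0$. Its $g$-self-dual part is therefore its anti-invariant part, which is $\xi^+=\frac12d\vp\circ JN$, where
\[N(v,w)=[Jv,Jw]-[v,w]-J[v,Jw]-J[Jv,w].\]
Let $\mathbb G$ be the Green operator of the Hodge Laplacian of $g$, and put $a=\mathbb Gd^*\xi=2\mathbb Gd^*\xi^+$. Then $da=\xi$.

The map $u\mapsto a$ is a fixed classical pseudodifferential operator of order $-2$. Evaluated on a $g$-unit vector $w\in T_xM$, its principal symbol is a constant multiple of $g(\zeta,JN(\zeta,w))/|\zeta|_g^4$. Because $N(J\zeta,w)=-JN(\zeta,w)$, the numerator changes sign under $\zeta\mapsto J\zeta$. It is thus the real part of a holomorphic quadratic polynomial. For a harmonic quadratic $q$ on $\R^4$, the Fourier transform of $q/|z|^4$ is a constant multiple of itself \cite[Chapter~III, Section~3]{Stein}. So the kernel $K$ of our operator satisfies
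\[ K(x,\exp_xz)(w)=\frac{\mathrm{Re}\,q(z)}{|z|^4}+O(|z|^{-1}),\qquad|\nabla_x^gK|_g\le Cr_x^{-3},\]
where $q$ is a holomorphic quadratic with bounded coefficients.

With $\chi$ as in Lemma~\ref{barrier} and $\chi_r=\chi(r_x/r)$, define $a_1(x)=\int\chi_rK(x,\cdot)\mu$. The bound for $a_2=a-a_1$ is immediate. In estimating $a_1$ we may discard any term $O(|z|^{-1})\mu$, since by \eqref{mono} its integral over $B(x,r)$ is $O(r)$. In particular we may replace $\mu$ by $\frac i2\pd\bar\pd|z|^2\we\om$, where $\pd,\bar\pd$ refer to $\C^2$. Now
\begin{equation}\label{ident}
\frac q{|z|^4}\,i\pd\bar\pd|z|^2=i\bar\pd\Big(\frac{q\,\pd|z|^2}{|z|^4}\Big)+\frac{2q}{|z|^2}\,i\pd\bar\pd\log|z|^2,
\end{equation}
and $\om$ differs by $O(|z|u)$ from a positive $(1,1)$-form on $\C^2$.

Wedge \eqref{ident} with $\chi_r\om$ and integrate. In the first term on the right we may replace $\bar\pd$ by $d$. Stokes' theorem moves the derivative onto $\chi_r$, giving $O(\nu(x,r))$. In the second term, $q/|z|^2$ is bounded and $i\pd\bar\pd\log|z|^2\we\om\ge-C|z|^{-1}\mu$. Its contribution is therefore at most
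\[ C\int\chi_r\,i\pd\bar\pd\log|z|^2\we\om+C'r\le C''(\nu(x,r)+r)\]
in absolute value, again by Stokes' theorem. The singularities at $z=0$ are too mild to give boundary terms. This bounds $a_1$, and the case $r=r_0$ gives $|a|_g\le C$.
\end{proof}

We next improve \eqref{mono} by comparing $\om$ with a mollification of itself. The scheme is modelled on the H\"older estimates for the complex Monge--Amp\`ere equation in \cite{DD}, with an energy inequality in place of pluripotential theory.

\begin{lemma}\label{decay}
There is a constant $k\ge1$ with the following property. Let $0<\delta\le1$ and $R\le r_0$. If $\nu(x,t)\le\delta$ for all $x$ and all $t\le R$, then $\nu(x,s)\le\delta/2$ for all $x$ and all $s\le(\delta/2)^kR$.
\end{lemma}

\begin{proof}
Put $r=\delta R$. The hypothesis and \eqref{mono} give
\begin{equation}\label{tail}
r\int_M(r_x+r)^{-3}\mu\le C\delta+Cr/R\le C\delta.
\end{equation}
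Fix vector fields $V_1,\dots,V_n$ that span each tangent space. For $h\in\R^n$, let $\Phi_h$ be the time-one flow of $\sum h_iV_i$, scaling the fields so that it moves points by at most $|h|$. A bar will denote the average of the pullbacks by $\Phi_h$ over $|h|\le r$. The map $h\mapsto\Phi_h(x)$ is a submersion near 0, so if $r_0$ is small the distribution of $\Phi_h(x)$ has density at most $Cr^{-4}$ on $B(x,r)$.

The form $\Phi_h^*\om$ is compatible with $J_h=\Phi_h^*J=J+O(r)$. Completing the square in its metric,
\[ \Phi_h^*\om(v,Jv)\ge-\tfrac14|(J-J_h)v|^2_{\Phi_h^*\tilde g}\ge-Cr^2(u\circ\Phi_h)|v|_g^2.\]
Averaging yields $\bar\om\we\om\ge-C_2\delta\mu$. From \eqref{dec} we also have $\om-\bar\om=dd^c(\vp-\bar\vp)+db_1$. Here $b_1$ is the sum of $a-\bar a$, a primitive of $\Om-\bar\Om$ of size $O(r)$, and the average of $(J-J_h)d(\vp\circ\Phi_h)$. Lemma~\ref{a}, the bound on $d\cG$ and \eqref{tail} show that $|b_1|_g\le C\delta$. So if
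\[ \psi=\vp+\frac{\vp-\bar\vp}{2C_2\delta},\qquad b=a+\frac{b_1}{2C_2\delta},\]
then $|b|_g\le C$ and
\[ (dd^c\psi+db)\we\om\le C\delta^{-1}dV-\tfrac12\mu.\]
Multiply by $e^{-p\psi}$, where $p>0$ is a constant with $p|b|_g^2\le\frac12$, and use \eqref{basic}:
\begin{equation}\label{energy}
\int_Me^{-p\psi}\big(\tfrac p2|d\psi|^2dV+\tfrac14\mu\big)\le\frac C\delta\int_Me^{-p\psi}dV.
\end{equation}

The average of $\cG(\Phi_h(x),\cdot)$ is at most $Cr^{-2}$, and differs from $\cG(x,\cdot)$ by at most $Cr\,r_x^{-3}$ where $r_x\ge2r$. By \eqref{tail},
\begin{equation}\label{diff}
(\bar\vp-\vp)(x)=\int_{B(x,2r)}\cG(x,\cdot)\,\mu+O(\delta).
\end{equation}
Let $u^*$ be the Hardy--Littlewood maximal function of $u$. Since $r^2\le\delta$, the right-hand side of \eqref{diff} is at most
\[ C\delta+C\int_0^r\min(\delta,t^2u^*(x))\frac{dt}t\le C\delta\log(2+u^*(x)).\]
In the same way $-\vp\le C\log(2+u^*)$. We can therefore fix $p$ so small that $e^{-p\psi}\le(2+u^*)^{1/2}$, and this has bounded integral by the weak $L^1$ inequality for $u^*$. For $f=e^{-p\psi/2}$, \eqref{energy} becomes
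\begin{equation}\label{fbound}
\int_M|df|^2dV+\int_Mf^2\mu\le C/\delta.
\end{equation}

Suppose now that $\nu(x,s)>\delta/2$ for some $s\le r$. Put $\rho^2=r_x^2+s^2$ and $H=\int_M\rho^{-2}\mu$. By \eqref{mono},
\[\int_{B(x,r)}\rho^{-2}\mu\ge c\int_s^r\nu(x,t)\frac{dt}t\ge c\delta\log\frac rs.\]
For $y\in B(x,s)$ we have $\cG(y,\cdot)\ge c\rho^{-2}$ and $B(y,2r)\supset B(x,r)$. So \eqref{diff} and the definition of $\vp$ give $-\psi\ge cH+c\log(r/s)-C$ on $B(x,s)$. Multiply the inequality of Lemma~\ref{barrier}, with $t=r_0$, by $f$ and integrate. Using \eqref{basic} and \eqref{fbound}, we find
\[ c\,\delta\,e^{cH}\Big(\frac rs\Big)^c\le C\int_Mf\mu+\int_M|df||d\ell|\,dV\le C\delta^{-1/2}(1+H)^{1/2}.\]
Thus $(r/s)^c\le C\delta^{-3/2}$, which forces $s>(\delta/2)^kR$ for a suitable $k$.
\end{proof}

\begin{prop}\label{C0}
We have $|\vp|\le C$, and the forms $a$ associated with all the solutions under consideration lie in a fixed compact subset of $C^0$. Moreover, for all $f\in C^\infty(M)$,
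\begin{equation}\label{Hardy}
\int_Mf^2\mu\le C\int_M(|df|^2+f^2)\,dV.
\end{equation}
\end{prop}

\begin{proof}
Let $R_0=r_0$ and $R_{j+1}=2^{-k(j+1)}R_j$. By Lemma~\ref{decay}, $\nu(x,t)\le2^{-j}$ for $t\le R_j$. Hence
\[|\vp(x)|\le C+C\int_0^{r_0}\nu(x,t)\frac{dt}t\le C+C\sum_j2^{-j}(j+1).\]
Lemma~\ref{a} with $r=R_j$ places $a$ within $C2^{-j}$ of a form whose $C^1$ norm is bounded in terms of $j$. The Arzel\`a--Ascoli theorem gives compactness.

By \eqref{dec}, $(dd^c\vp+da)\we\om=2\,dV-\mu$. Multiplying by $f^2e^{-p\vp}$ and integrating,
\begin{multline*}
\int_M e^{-p\vp}f^2\big(\mu+p|d\vp|^2dV\big)\\
\le\int_M e^{-p\vp}\Big(2f^2+pf^2|d\vp||a|+2|f||df|(|d\vp|+|a|)\Big)dV.
\end{multline*}
Since $|a|^2dV\le C\mu$ and $\vp$ is bounded, Young's inequality with a small fixed $p>0$ gives \eqref{Hardy}.
\end{proof}

\section{Estimates along the tori}\label{est}

Now fix an admissible triple $(X,Y,\tau)$. For a local primitive $t$ of $\tau$,
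\[ \mathcal L_{Y+tX}\,\om=\gamma'+t\gamma_X,\qquad\text{where}\quad\gamma'=d\,i_Y\om+\tau\we i_X\om.\]
The form $\gamma'$ is globally defined. Set
\[ S=|\gamma_X|+|\gamma'|,\qquad P=\om(X,Y),\qquad Q=(1+P^2)^{1/2}.\]
Without symmetry, the two integrals in the next lemma would only be $O(\La)$.

\begin{lemma}\label{small}
We have $|dP|\le C\sqrt u\,S$, and
\[ \int_MS^2dV\le C\La^{1/2},\qquad\int_MuQ\,dV\le C\La^{3/4}.\]
\end{lemma}

\begin{proof}
For commuting vector fields $V,V'$, Cartan's formula gives
\begin{equation}\label{Cartan}
d\big(\om(V,V')\big)=i_V\mathcal L_{V'}\om-i_{V'}\mathcal L_V\om.
\end{equation}
Apply this to $X$ and $Y+tX$, with $t$ vanishing at the point considered, to get the first claim.

Lemma~\ref{Lie} bounds $\int|\gamma_X|^2dV$ by a constant. The same choice of $t$ shows that $\gamma'$ has type $(1,1)$ and that $\gamma'\we\om$ is bounded, so the self-dual part of $\gamma'$ is bounded. By Stokes' theorem,
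\[ \Big|\int_M\gamma'\we\gamma'\Big|=2\,\Big|\int_Mi_Y\om\we\tau\we\gamma_X\Big|\le C\int_Mu|\gamma_X|\,dV\le C\La^{1/2}.\]
This proves the second claim.

Finally, apply \eqref{Hardy} to $f=(Q+\ep u)^{1/2}$, with $\ep=\La^{-1/4}$. We have $f^2\le Cu$ and $|df|^2\le CS^2/\ep+\ep|du|^2/u$. With \eqref{du}, this gives $\int uQ\,dV\le C(\La^{1/2}/\ep+\ep\La+1)\le C\La^{3/4}$.
\end{proof}

Where $X\ne0$, define
\begin{equation}\label{lambda}
\la=-\frac{\om(Y,JX)}{\om(X,JX)},
\end{equation}
so that $Y+\la X$ is $\tilde g$-orthogonal to $X$. This field would preserve $J$ if $d\la$ were equal to $\tau$. We estimate the difference.

\begin{lemma}\label{slope}
Fix $\kappa>0$. Wherever $|X|^2\ge\kappa u$, we have
\[ \sqrt u\,|d\la-\tau|\le C_\kappa\Big(\frac Qu|\gamma_{JX}|+S\Big).\]
\end{lemma}

\begin{proof}
At such a point $x$ we have $|\la|\le C_\kappa$. Choose the primitive $t$ with $t(x)=\la(x)$, and put $W=Y+tX$. This field commutes with $JX$, and $\om(W,JX)=(t-\la)|X|^2$. By \eqref{Cartan}, at $x$,
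\[ |X|^2(\tau-d\la)=i_W\gamma_{JX}-i_{JX}(\gamma'+\la\gamma_X).\]
It remains to observe that, at $x$,
\[ |X|^2|W|^2=|X|^2|Y|^2-\langle X,Y\rangle^2=P^2+dV(X,JX,Y,JY)\le CQ^2.\qedhere\]
\end{proof}

\section{Degenerate forms and Liouville's theorem}\label{liou}

This section concerns only the background structure. Let $\cH$ be the compact bundle over $M$ of non-negative $(1,1)$-forms $\varpi$ with $\Om\we\varpi=dV_g$. The form $\om/u$ is a section of it. For a 2-form $\Theta$, write $\Theta[\varpi]=(\Theta\we\varpi)/dV_g$. Where $Q/u$ is small, $\om/u$ is close to the compact set
\[ \cD=\{\varpi\in\cH:\ \varpi^2=0,\ \varpi(X,Y)=0\}.\]
An element of $\cD$ is determined by its kernel, a complex line $\C v$ modulo which $X$ and $Y$ are dependent over $\R$. For such an element, $\Theta[\varpi]=\Theta(v,Jv)/|v|_g^2$.

Let $M_0$ be the open set where $X,Y$ are independent over $\C$. Then $\cD$ is the disjoint union of three pieces:
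\begin{itemize}
\item the open subset $\cD_1\cong M_0\times\R$, where $(x,\la)$ corresponds to the kernel $\C W$ with $W=Y+\la X$;
\item the subset $\cD_2\cong M\setminus Z$, where the kernel is $\C X$;
\item the part $\cD_3$ lying over $Z$.
\end{itemize}
On $\cD_1$ the coordinate $\la$ is given by \eqref{lambda}, with $\varpi$ in place of $\om$.

The graphs $\la=t$ of the local primitives of $\tau$ foliate $M\times\R$. On forms on $M$ that depend on the parameter $\la$, the exterior derivative along the leaves is $d'=d+\tau\we\pd_\la$. The vector fields
\[ V_1=W,\qquad V_2=JW+\tau(JW)\,\pd_\la\]
are tangent to the leaves. On a leaf they correspond to $Y+tX$ and $J(Y+tX)$, so they commute, and for functions $\psi$ on $M\times\R$,
\begin{equation}\label{leaf}
d'Jd'\psi\,(W,JW)=(V_1^2+V_2^2)\psi.
\end{equation}
They are complete, because $|\tau(JW)|\le C(1+|\la|)$.

The resulting action of $\R^2$ preserves $M_0\times\R$. Indeed, on a leaf $V_1$ and $V_2$ commute with $X$ and $W$, so they preserve the set where these two are dependent over $\R$. If instead $X,W$ span a complex line at a point, they do so along their whole local orbit through that point, and both $V_1$ and $V_2$ are tangent to this orbit. Likewise $X$ and $JX$ generate an action of $\R^2$ on $M\setminus Z$.

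The next lemma is a form of the principle that harmonic measures on parabolic leaves are invariant; compare \cite{Gar}.

\begin{lemma}\label{parab}
Let $V_1,V_2$ generate an action of $\R^2$ on a manifold $\cO$. Let $m'$ be a positive Radon measure with $\int(V_1^2+V_2^2)f\,dm'=0$ for all $f\in C_c^\infty(\cO)$. If $A_1,A_2\in L^2(m')$ are smooth and $V_1A_2-V_2A_1\in L^1(m')$, then
\[\int_\cO(V_1A_2-V_2A_1)\,dm'=0.\]
\end{lemma}

\begin{proof}
For $0\le f\in C_c^\infty(\cO)$, the function $z\mapsto\int f(z\cdot p)\,dm'(p)$ is non-negative and harmonic on $\R^2$, hence constant. So $m'$ is invariant.

Given a compact set $K\subset\cO$, choose such an $f$ with $f(z\cdot p)=1$ for $p\in K$ and $|z|\le1$. For any $\ep>0$ there is $\sigma\in C_c^\infty(\R^2)$, equal to 1 on the unit disc, with $\int|\nabla\sigma|^2\le\ep$. The function $\Phi(p)=\int\sigma(z)^2f(z\cdot p)\,dz$ is smooth, has compact support, is at least 1 on $K$, and satisfies
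\[|V_i\Phi|^2\le4\Phi\int|\nabla\sigma(z)|^2f(z\cdot p)\,dz.\]
Let $\chi=\theta\circ\Phi$, where $\theta\colon\R\to[0,1]$ is a fixed smooth function with $\theta(0)=0$ and $\theta=1$ on $[1,\infty)$. Then $\chi=1$ on $K$, and invariance gives $\int|V_i\chi|^2dm'\le C\ep\int f\,dm'$. Hence
\[ \int\chi\,(V_1A_2-V_2A_1)\,dm'=\int(A_1V_2\chi-A_2V_1\chi)\,dm'\]
tends to zero with $\ep$. The integral in the statement is therefore bounded in absolute value by that of $|V_1A_2-V_2A_1|$ over $\cO\setminus K$, and $K$ is arbitrary.
\end{proof}

We combine this with a duality argument in the manner of Sullivan \cite{Sul}.

\begin{prop}\label{corr}
For every smooth $1$-form $b$ on $M$ there exist $\psi_0\in C^\infty(M)$ and $\psi_1\in C_c^\infty(M_0\times\R)$ such that
\[ \big(\Om+db+dd^c\psi_0+d'Jd'\psi_1\big)[\varpi]>\tfrac12\qquad\text{for all }\varpi\in\cD,\]
the last term being extended by zero outside $\cD_1$.
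\end{prop}

\begin{proof}
Suppose not, and recall that $\Om[\varpi]=1$. The Hahn--Banach theorem in $C(\cD)$ provides a probability measure $m$ that annihilates all the functions $dd^c\psi_0[\varpi]$ and $d'Jd'\psi_1[\varpi]$, and has $\int db[\varpi]\,dm\le-\frac12$. Call a measure \emph{closed} if it annihilates $d\beta[\varpi]$ for each smooth 1-form $\beta$ on $M$. We reach a contradiction by showing that the restrictions $m_i$ of $m$ to $\cD_i$ are closed.

By \eqref{leaf}, Lemma~\ref{parab} applies to $m'=|W|_g^{-2}m_1$ on $M_0\times\R$. Take $A_1=\beta(W)$ and $A_2=\beta(JW)$, so that $V_1A_2-V_2A_1=d\beta(W,JW)$. The integrability conditions hold because $m_1$ is finite. Thus $m_1$ is closed.

It follows that $m_2+m_3$ annihilates every $dd^c\psi_0[\varpi]$. Taking $\psi_0$ with compact support in $M\setminus Z$, we can apply the lemma to $|X|_g^{-2}m_2$ and the fields $X,JX$. So $m_2$ is closed, and $m_3$ annihilates every $dd^c\psi_0[\varpi]$.

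Let $\Sigma_j$ be connected curves as in Definition~\ref{def}, and let $I$ be the finite set of their intersection points. Take $\psi_0=f\,\mathrm{dist}(\cdot,\Sigma_j)^2$, where $f\ge0$ is supported near a point of $\Sigma_j\setminus I$. Along $\Sigma_j$ we have $dd^c\psi_0(v,Jv)=4f|v^\perp|_g^2$. Hence, over $\Sigma_j\setminus I$, the measure $m_3$ is carried by forms whose kernel is $T\Sigma_j$. By Weyl's lemma, its projection to $\Sigma_j\setminus I$ has a non-negative harmonic density with respect to area. Such a function on a punctured compact Riemann surface is constant, so this part of $m_3$ is closed. What remains lies over $I$, and it vanishes, as one sees by taking $\psi_0=|z|^2$ near each point of $I$.
\end{proof}

\section{Solution of the Calabi--Yau problem}\label{sol}

\begin{theorem}\label{apriori}
If $(M,J)$ has an admissible triple, then $\La\le C$.
\end{theorem}

\begin{proof}
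Let $A=4(C_0+2)$, with $C_0$ as in \eqref{TWY}. By Proposition~\ref{C0}, there is a smooth 1-form $b$, belonging to a finite list independent of $\om$, with $|a-b|_g\le1/A$. For each $b$ in the list fix $\psi_0,\psi_1$ as in Proposition~\ref{corr}. Their norms then count as constants. Let $K\subset\cD_1$ be the support of $\psi_1$.

We first transfer $\psi_1$ to $M$. Choose $\kappa>0$ with $\varpi(X,JX)\ge3\kappa$ on $K$. Let $\theta(x,\la)$ be a form on $M$ depending on $\la$ and supported in $K$. For $\varpi\in\cH$ over $x$, with $\la(\varpi)$ given by \eqref{lambda}, put
\[ \widehat\theta(\varpi)=\begin{cases}\theta(x,\la(\varpi))&\text{if }\varpi(X,JX)>\kappa,\\ 0&\text{if }\varpi(X,JX)<2\kappa.\end{cases}\]
The compact set on which $\kappa\le\varpi(X,JX)\le2\kappa$ and $(x,\la(\varpi))\in K$ misses $\cD$. So the definition is consistent on a neighbourhood of $\cD$. Shrink this neighbourhood so that the strict inequality of Proposition~\ref{corr} persists on it. By compactness of $\cH$, it contains $\om/u$ wherever $Q/u<\ep_0$, for some constant $\ep_0>0$.

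On the open set $\{Q/u<\ep_0\}$ we evaluate at $\varpi=\om/u$, and so regard $\widehat\theta$ as a smooth form on $M$. It satisfies
\begin{equation}\label{chain}
d\widehat\theta=\widehat{d'\theta}+(d\la-\tau)\we\widehat{\pd_\la\theta},
\end{equation}
the last term being zero where $|X|^2<2\kappa u$. On the same set,
\begin{equation}\label{pos}
\big(\Om+db+dd^c\psi_0+\widehat{d'Jd'\psi_1}\big)\we\om\ge\tfrac12\mu.
\end{equation}

Given $0<\ep<\ep_0$, choose a smooth $\chi_\ep\colon[0,\infty)\to[0,1]$ that equals 1 near 0, vanishes on $[\ep,\infty)$, and has $|s\chi_\ep'(s)|\le\ep$. Constants depending on $\ep$ will be written $C_\ep$. Define, on all of $M$,
\[ \chi=\chi_\ep(Q/u),\qquad f=\psi_0+\chi\widehat{\psi_1},\qquad\eta=d\psi_0+\chi\,\widehat{d'\psi_1},\]
and let
\[ \cR=|d\chi|+(1-\chi)\sqrt u+\chi\,1_{\{|X|^2\ge\kappa u\}}|d\la-\tau|.\]
We have $|f|\le C$, and \eqref{chain} gives $|df-\eta|\le C\cR$. Since $g$-bounded 1-forms have norm $O(\sqrt u)$, \eqref{chain} and \eqref{pos} also give
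\begin{equation}\label{pos2}
(\Om+db+dJ\eta)\we\om\ge\tfrac12\mu-C\sqrt u\,\cR\,dV\ge\tfrac14\mu-C\cR^2dV.
\end{equation}

The error $\cR$ is controlled by Section~\ref{est}. Indeed,
\[ u|d\chi|^2\le C_\ep S^2+2\ep^2\frac{|du|^2}u,\qquad u^2(1-\chi)^2\le C_\ep\,uQ,\]
and by Lemma~\ref{slope} the last term of $\cR$ contributes at most $C(\ep^2|\gamma_{JX}|^2+S^2)$ to $u\cR^2$. From \eqref{du} and Lemmas~\ref{Lie} and~\ref{small},
\begin{equation}\label{err}
\int_Mu\cR^2dV\le C\ep^2\La+C_\ep\La^{3/4}.
\end{equation}

We finish with an integral version of Yau's second-order estimate. Set
\[ v=\log u+A(f-\vp),\qquad\zeta=d\log u+A\big(\eta-d\vp+J(a-b)\big).\]
By \eqref{dec}, $dJ\zeta=dd^c\log u+A(\Om+db+dJ\eta-\om)$. So \eqref{TWY} and \eqref{pos2} imply
\[ dJ\zeta\we\om\ge2\mu-C(1+\cR^2)\,dV.\]
On the other hand $dv-\zeta=A(df-\eta)-AJ(a-b)$, and the choice of $b$ gives
\[ -\langle dv,\zeta\rangle\,dV\le\tfrac14|dv-\zeta|^2dV\le\tfrac12\mu+C\cR^2dV.\]
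After multiplication by $e^v$, the left-hand sides of these two inequalities have the same integral, by \eqref{basic}. Therefore
\[\int_Me^v\mu\le C\int_Me^v(1+\cR^2)\,dV.\]
As $f$ and $\vp$ are bounded, $cu\le e^v\le Cu$. Hence \eqref{err} yields
\[ \La\le C+C\ep^2\La+C_\ep\La^{3/4},\]
where $C$ does not depend on $\ep$. Fix $\ep$ with $C\ep^2\le\frac12$ to conclude.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
A solution lifts to a solution on any finite cover. The $C^\infty$ bounds therefore follow from Section~\ref{sym}, Theorem~\ref{apriori}, Proposition~\ref{L2} and the higher-order estimates quoted after \eqref{TWY}. Uniqueness is Donaldson's result \cite{Don}; see also \cite[Proposition~3.2]{FLSV}. Let $\mathcal Z$ be the space of closed anti-invariant 2-forms.

Suppose that $h_J^-=b^+-1$. We use the continuity method, as in \cite{Don,W,DLZ}, for the normalized volume forms $e^{sF+c_s}\Om^2$ with $0\le s\le1$. The set of solvable $s$ contains 0, and it is closed by the estimates. To see that it is open, let $\om$ be a solution. Its harmonic self-dual forms are exactly $\R\om\oplus\mathcal Z$. On coexact 1-forms, in H\"older spaces, consider the map
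\[\alpha\longmapsto\big((\om+d\alpha)^2-\om^2,\ (d\alpha)^{2,0}+(d\alpha)^{0,2}\big).\]
Its first component has integral zero, and its second is $L^2$-orthogonal to $\mathcal Z$. The space of such pairs is identified with the self-dual forms orthogonal to the harmonic ones. The derivative at 0 then becomes $d^+$, which is an isomorphism by Hodge theory. The inverse function theorem and elliptic regularity give openness.

Suppose instead that $h_J^-<b^+-1$. Then there is a non-zero $g$-harmonic self-dual form $\xi$ that is $L^2$-orthogonal to $\Om$ and $\mathcal Z$. Its $(1,1)$-part is $f\Om$, where $f\not\equiv0$ and $\int f\,dV_g=0$. Rescale so that $|f|\le1$. Any solution has $\int f\mu=\int\xi\we\om=\int\xi\we\Om=0$. Since $u\ge2e^{F/2}$,
\[ \int_M(1+f)e^{F/2}dV_g\le\frac12\int_M(1+f)\mu=\int_MdV_g.\]
For the normalized choice $e^F=1+\ep f$, the left side exceeds the right by $\frac\ep2\int f^2dV_g+O(\ep^2)$. So there is no solution when $\ep>0$ is small.
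\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
A toric 4-manifold has $b^+=1$. A 4-dimensional nilmanifold has zero signature and Euler number, so $b^+=b_1-1$. This equals 1 for $\Nil^4$ and 2 for $\Nil^3\times\R$. The condition $h_J^-=b^+-1$ is automatic when $b^+=1$, which proves (1) and (2).

In (3), $M$ has a finite regular cover that is a nilmanifold, and Example~\ref{nil} gives an admissible triple there. For $\Nil^3\times\R$, the closed left-invariant 2-forms make up a hyperplane in the space of all left-invariant 2-forms. This hyperplane meets the plane of anti-invariant forms non-trivially, so $h_J^-=1$. In both cases the problem is solvable on the cover. By uniqueness the solution is fixed by the deck transformations, and it descends to $M$.
\end{proof}

\begin{rem}
Donaldson's conjecture, as stated in \cite[Conjecture~1.1]{TWY}, allows $\Om$ merely to tame $J$. The estimates of Theorem~\ref{main} extend to that case. If $[\Om]$ contains no compatible form there is nothing to prove, and otherwise we may fix one and use it in place of $\Om$. Because of the Hahn--Banach argument, the dependence of our constants on $(\Om,J)$ is not explicit.
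\end{rem}

\subsection{Conclusion}\label{concl}
For the structures in Theorem~\ref{main}, the only obstruction to a Calabi--Yau theorem is the linear one measured by $h_J^-$. The first place where unipotence matters is Lemma~\ref{small}: the failure of $\gamma'$ to be exact is controlled by $\gamma_X$, which is bounded in $L^2$. If the monodromy is hyperbolic, the same integration by parts gives only $\int S^2dV\le C\La$, and our argument stops. In particular we do not settle the problem for arbitrary volume forms on quotients of $\Sol^3\times\R$. Left-invariant structures on that group are preserved by the central vector field, so it is natural to ask whether a single nowhere-vanishing symmetry of $J$ is enough.

\end{document}
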